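\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\oD}{\overline{\mathbb{D}}}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Essentially normal operators without invariant subspaces]{Mixing compact perturbations of normal operators without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that a compact perturbation of a normal operator on a complex Hilbert space need not have a non-trivial closed invariant subspace. This answers the invariant subspace problem for essentially normal operators. The perturbation can have arbitrarily small norm, and the perturbed operator can be topologically mixing. Moreover, each proper closed subset of the unit circle is the unimodular part of the spectrum of an essentially normal contraction without invariant subspaces.
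\end{abstract}

\maketitle

\section{Introduction and main result}

An operator $T$ on a complex separable Hilbert space is topologically mixing if, for any non-empty open sets $U$ and $V$, the set $T^j(U)$ meets $V$ for all large $j$. Background on linear dynamics can be found in \cite{BayMath}, \cite{GEP} and \cite{GMM}. Mixing is usually derived from a large supply of eigenvectors, and it is natural to ask how small this supply can be. Beise, Frerick and M\"uller (\cite{BFM}) confined the unimodular eigenvalues of a mixing Taylor shift $f\mapsto (f-f(0))/z$ on a Bergman space to an arbitrary infinite closed subset of the unit circle $\T$. In their examples, parts of the spectrum inside and outside $\T$ touch at ``bridge points'', and quasi-analyticity forces the eigenvectors from either side to span a dense subspace. On a bounded domain the Taylor shift inverts multiplication by $z$ up to an operator of rank one. It is therefore essentially normal, that is, $T^*T-TT^*$ is compact (see \cite{ACM}).

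The extreme form of a lack of eigenvectors is the lack of any non-trivial closed invariant subspace. We then say that $T$ has no invariant subspaces. Such operators were found on Banach spaces by Enflo (\cite{Enflo}) and Read (\cite{Read}), and Read's method was adapted to Hilbert space, with partial results, in \cite{GR}. The first example on a Hilbert space was obtained very recently (\cite{Cl}). Quasinilpotent examples and further developments are given in \cite{QQ}, \cite{Lp} and \cite{Conv}.

This leaves the classical question of how close to a normal operator such an example can be. Invariant subspaces exist for subnormal operators (\cite{Br1}), for hyponormal operators whose spectrum has interior points (\cite{Br2}), and for contractions whose spectrum contains $\T$ (\cite{BCP}). Whether they exist for all essentially normal operators is a long-standing problem. By \cite{BDF} it is equivalent to the same problem for compact perturbations of normal operators. It was studied by means of Lomonosov's inequality (\cite{Lo}) by Brown (\cite{Br3}) and by Simoni\v c (\cite{Si}), who found invariant real subspaces for compact perturbations of self-adjoint operators. Quasinilpotent examples cannot decide it, since an essentially normal quasinilpotent operator is compact. To our knowledge the problem has remained open.

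In this paper we answer it in the negative, with operators which are also topologically mixing. The proof is self-contained apart from standard tools and two approximation theorems for normal operators, which are stated in Remark \ref{tools}. It does not use the recent constructions quoted above, and no priority is claimed for features it may share with them. The inductive choice of parameters by compactness is in the tradition of Read. Weighted shifts with slowly varying weights are used as in Berg's work (\cite{Berg2}). The idea of obtaining mixing from two parts of the spectrum which touch on $\T$ is taken from \cite{BFM}.

We write $\DD_r:=\{z\in\C:|z|<r\}$ and $\DD:=\DD_1$. On the closed disc $\Delta:=\{w:|w-1/2|\le 1/2\}$ we consider the functions
\[
\Psi_\pm(w):=\frac{1}{5\pm\pi i-\log w}\quad(w\ne0),\qquad \Psi_\pm(0):=0,
\]
with the principal branch of the logarithm. They belong to the disc algebra $A(\Delta)$. We put $K_\pm:=\Psi_\pm(\Delta)$ and $K:=K_+\cup K_-$. The sets $K_\pm$ are closed Jordan domains and are complex conjugates of each other. For $0\ne z\in K_\pm$ we have $\re(1/z)\ge5$ and $\pi/2<\pm\im(1/z)<3\pi/2$. Hence $|z|\le1/5$ on $K$, and $K$ lies in the cusp
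\[
\Sigma:=\{x+iy:\ x\ge0,\ |y|\le10x^2\}.
\]
Since $|1-iz|^2=1+|z|^2(1-2\im(1/z))$, we also have
\begin{equation}\label{sides}
|1-iz|<1\quad(z\in K_+\setminus\{0\}),\qquad |1-iz|>1\quad(z\in K_-\setminus\{0\}).
\end{equation}

We call a compact connected set $E\subset\C$ \emph{admissible} if $K\subset E$ and if there is $s>0$ such that $E\cap\DD_s\subset\Sigma$ and the interval $(-s,0)$ lies in the unbounded component of $\C\setminus E$. In particular, $K$ is admissible.

\begin{thm}\label{main}
Let $N$ be a normal operator on a separable Hilbert space whose spectrum $E$ is admissible, and let $\eps>0$. Then there is a compact operator $C$ with $\|C\|<\eps$ such that $B=N+C$ has no non-trivial closed invariant subspace and $T=I+iB$ is topologically mixing. Moreover, $\sigma(B)=E$ and $\|B\|=\|N\|$.
\end{thm}

\begin{remark}
The operator $T$ is itself a compact perturbation of a normal operator and has no invariant subspaces. For $E=K$ its spectrum consists of two Jordan domains, one on either side of $\T$, which touch at the point $1$.

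The theorem also shows that the result of Brown, Chevreau and Pearcy (\cite{BCP}) is best possible: \emph{a closed set $Z\subset\T$ equals $\sigma(B)\cap\T$ for some contraction $B$ without invariant subspaces if and only if $Z\ne\T$.} Indeed, let $Z$ be contained in a closed arc $\Gamma\ne\T$. Let $E$ be the union of $K$, of $\frac12\Gamma$, of $\{tz:z\in Z,\ \frac12\le t\le1\}$, and of an arc which leads from a point of maximal modulus of $K$ to $\frac12\Gamma$ with strictly increasing modulus. Then $E$ is admissible, $E\subset\oD$ and $E\cap\T=Z$. In particular, a contraction with spectral radius one need not have invariant subspaces.
\end{remark}

\section{Proof of Theorem \ref{main}}

We fix an admissible set $E$ and put $\mu:=\max_{z\in E}|z|$. For $\delta>0$ let $E_\delta$ be the polynomially convex hull of the closed $\delta$-neighbourhood of $E$. By $\OO$ we denote the algebra of germs of holomorphic functions at $0$. For $f\in\OO$ we write $\hat f(j)$ for the Taylor coefficients and $\ord f$ for the order of vanishing at $0$. We put $|f|_r:=\sup_{\DD_r}|f|$, with $|f|_r=\infty$ if $f$ does not extend to $\DD_r$. The Bergman space of $\DD_r$ with respect to area measure is denoted by $A^2_r$. Note that $\|z^j\|_{A^2_r}\le2r$ for $r\le1$ and $j\ge0$. The standard basis of $\C^L$ is $e_0,\dots,e_{L-1}$, and $S_L$ is the forward shift on $\C^L$. Finally, $P_\nu$ is the orthogonal projection onto $\spn\{e_j:j<\nu\}$.

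The operator $B$ will be the adjoint of multiplication by $z$ on a Hilbert space completion of $\OO$. Modulo compact operators, this multiplication will be a direct sum of almost normal nilpotent matrices. Each of these matrices contains, as compressions, many approximate copies of one fixed quasinilpotent operator $R$. The cusp at $0$ will allow us to show that, for a vector and a functional which annihilates its orbit, only a small proportion of these copies matters.

\begin{remark}\label{tools}
1. We use the following two results.
\begin{itemize}
\item Lin's theorem (\cite{Lin}): For each $\eps>0$ there is $\delta>0$ such that every square matrix $A$, of any size, with $\|A\|\le\mu$ and $\|A^*A-AA^*\|<\delta$ is within distance $\eps$ of a normal matrix.
\item The Weyl--von Neumann--Berg theorem (\cite{Berg1}, see \cite[Section II.4]{Dav}): If two normal operators $N,N'$ on separable Hilbert spaces have the same spectrum, without isolated points, then for each $\eps>0$ there is a unitary $U$ such that $UN'U^*-N$ is compact and of norm less than $\eps$.
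\end{itemize}

2. Let $t_k,\delta_k>0$ and $z_k\in\C$ satisfy $t_k\to0$, $\delta_k/t_k\to0$ and $z_k/t_k\to\zeta\in\C\setminus[0,\infty)$. Then
\begin{equation}\label{cusp}
\liminf_{k\to\infty}\ \dist(z_k,E_{\delta_k})/t_k>0 .
\end{equation}
To see this, take a compact connected set $D\subset\C\setminus[0,\infty)$ which contains $-1$ and a disc about $\zeta$. Consider the union of $t_kD$, the segment $[-s/2,-t_k]$ and a fixed path from $-s/2$ to $\infty$ in $\C\setminus E$. Since $E\cap\DD_s\subset\Sigma$, this connected unbounded set has distance at least $ct_k$ from $E$, for some $c>0$ and all large $k$. So it eventually does not meet $E_{\delta_k}$.
\end{remark}

The following theorem is our main tool. It is essential that the width $n$ of the gap in its conclusion does not depend on $L$.

\begin{thm}\label{key}
Let $L,n\in\N$, $0<r<1$ and $C,\eta>0$, and let $\mathcal F\subset A^2_r$ be compact with $\ord F<n$ for all $F\in\mathcal F$. Then the following holds for all sufficiently large $\gamma>0$. Suppose that $F\in\mathcal F$, that $\|a\|_{A^2_r}\le C$, and that $\ell$ is a linear functional on $\OO$ with
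\begin{itemize}
\item[(i)] $|\ell(f)|\le C\|f\|_{A^2_r}$ for $f\in A^2_r$,
\item[(ii)] $|\ell(z^j)|\le C/\gamma$ for $j\ge L$,
\item[(iii)] $|\ell(q\cdot(a+\gamma z^LF))|\le C\max_{E_{1/\gamma^2}}|q|$ for all rational functions $q$ with poles off $E_{1/\gamma^2}$.
\end{itemize}
Then there is $\nu\in\{0,\dots,L\}$ such that
\[
|\hat a(j)|\le\eta\quad(j<\nu)\qquad\text{and}\qquad|\ell(z^j)|\le\eta\quad(\nu+n\le j<L).
\]
\end{thm}

\begin{proof}
1. Otherwise there are $\gamma_k\to\infty$ and $F_k,a_k,\ell_k$ which satisfy the assumptions but not the conclusion. We pass to subsequences whenever convenient. Thus $F_k\to F\in\mathcal F$ in norm, $a_k\to a$ weakly, and the restrictions of the $\ell_k$ to $A^2_r$ converge weakly to some $\ell$. By (ii), $\ell$ vanishes on $z^LA^2_r$. Put $\nu:=\min(\ord a,L)$ and $\iota:=\ord F<n$. As $\hat a_k(j)\to0$ for $j<\nu$, we get a contradiction once we show that $\ell(z^j)=0$ for $\nu+n\le j<L$. We may assume $\nu+n<L$.

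Write $F=z^\iota g$, and choose $0<r'<r$ such that $g$ has no zeros in $\overline{\DD_{r'}}$. The functions $z^LF_k+a_k/\gamma_k$ converge to $z^{L+\iota}g$ in $A^2_r$. By Hurwitz's theorem they have, for large $k$, exactly $L+\iota$ zeros $z_{k,1},\dots,z_{k,L+\iota}$ in $\DD_{r'}$, and these tend to $0$. We number them by increasing modulus and write
\[
a_k+\gamma_kz^LF_k=\gamma_kp_kg_k,\qquad p_k(z):=\prod_{j=1}^{L+\iota}(z-z_{k,j}).
\]
Then $g_k\to g$ in $A^2_r$. This is clear on $\{r'\le|z|<r\}$, and on $\DD_{r'}$ it follows from the maximum principle. For $j<L$, the coefficient $c_{k,j}$ of $z^j$ in $\gamma_kp_k$ equals that of $a_k/g_k$, and so it converges to that of $a/g$. Hence these coefficients are bounded, and $c_{k,\nu}$ has a non-zero limit. In particular, $t_k:=|z_{k,\nu+1}|$ is positive for large $k$.

2. We may assume that $z_{k,j}/t_k\to\zeta_j\in\C\cup\{\infty\}$ for each $j$. Let $\zeta_1,\dots,\zeta_\sigma$ be the finite limits, and put $p(w):=\prod_{j\le\sigma}(w-\zeta_j)$. Since $|\zeta_{\nu+1}|=1$, we have $\sigma>\nu$ and $o:=\ord p\le\nu$. The polynomials
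\[
\prod_{j\le\sigma}(w-z_{k,j}/t_k)\prod_{j>\sigma}(1-t_kw/z_{k,j})
\]
converge to $p$ and are constant multiples of $p_k(t_kw)$. For $\nu<j<L$, the quotient of their $j$-th and $\nu$-th coefficients is $t_k^{j-\nu}c_{k,j}/c_{k,\nu}$, which tends to $0$. So $p$ has no terms of degree strictly between $\nu$ and $L$. It follows that $\sigma\ge L$ and that $p$ has at most $(\nu-o+1)+(\sigma-L+1)$ non-zero terms.

We apply Descartes' rule of signs to the real polynomial whose coefficients are the real parts of those of $p$. It shows that $p$ has at most $\nu-o+\sigma-L+1$ zeros in $(0,\infty)$, counted with multiplicity. Consequently there is a set $\mathcal J$ of exactly $L-\nu-1$ indices $j$ with $\zeta_j\in\C\setminus[0,\infty)$.

3. By Vieta's formula and since $\sigma\ge L$,
\[
|c_{k,\nu}|\le\binom{L+\iota}{\nu}\gamma_k\prod_{j>\nu}|z_{k,j}|=O(\gamma_kt_k^{L-\nu}).
\]
So $\gamma_kt_k^{L-\nu}$ is bounded away from $0$, and in particular $\gamma_k^{-2}/t_k\to0$. For
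\[
q_k(z):=\gamma_k^{-1}\prod_{j\in\mathcal J}(z-z_{k,j})^{-1}
\]
we therefore obtain from \eqref{cusp} that
\[
\max_{E_{1/\gamma_k^2}}|q_k|=O\big(\gamma_k^{-1}t_k^{-(L-\nu-1)}\big)=O(t_k)\to0 .
\]
On the other hand, $q_k\gamma_kp_kg_k\to z^{\nu+\iota+1}g$ in $A^2_r$. Applying (iii) to $hq_k$, we find that $\ell(hz^{\nu+\iota+1}g)=0$ for each polynomial $h$. If $j\ge\nu+n$, then $j\ge\nu+\iota+1$, and since $g(0)\ne0$ we can choose $h$ with $hz^{\nu+\iota+1}g-z^j\in z^LA^2_r$. Thus $\ell(z^j)=0$.
\end{proof}

\begin{remark}\label{division}
We also need a much simpler statement on division. \emph{Let $\mathcal G\subset A^2_r$ be weakly compact with $\ord G<L$ for all $G\in\mathcal G$, and let $\eta>0$. If $\rho>0$ is small enough, then for each $G\in\mathcal G$ there is $q\in\OO$ with}
\[
q(0)=0,\qquad|q|_\rho\le\eta,\qquad\|qG-z^L\|_{A^2_r}\le\eta .
\]
Indeed, suppose that this fails for $\rho_k\to0$ and $G_k\in\mathcal G$. We may assume that $G_k\to G\in\mathcal G$ weakly, hence locally uniformly. Let $\nu:=\ord G<L$. By Hurwitz's theorem, $G_k=p_kg_k$ with monic polynomials $p_k\to z^\nu$ of degree $\nu$ and with $|g_k|\ge c>0$ on a fixed disc about $0$. Then $q_k:=z^{L-\nu}/g_k$ satisfies $q_k(0)=0$, $|q_k|_{\rho_k}\to0$ and $q_kG_k=z^{L-\nu}p_k\to z^L$, a contradiction.
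\end{remark}

Next we describe the quasinilpotent operator $R$.

\begin{example}\label{model}
Let $V$ be the operator on $L^2(0,1)$ given by $Vf(t)=\int_0^te^{u-t}f(u)\,du$. It is quasinilpotent and injective, and it has dense range. It is the compression of the convolution with $e^{-t}1_{(0,\infty)}$ on $L^2(\R)$, which leaves $L^2(0,\infty)$ and $L^2(1,\infty)$ invariant. Hence, for $\Psi\in A(\Delta)$, the operator $\Psi(V)$ is defined as a norm limit of polynomials in $V$ and is the compression of the Fourier multiplier with symbol $\Psi(1/(1+i\tau))$, $\tau\in\R$. We put
\[
R_\pm:=\Psi_\pm(V),\qquad R:=R_+\oplus R_-\quad\text{on}\quad\mathcal K:=L^2(0,1)\oplus L^2(0,1).
\]
As $\Psi_\pm(0)=0$, the operator $R$ is quasinilpotent. As $w/\Psi_\pm(w)$ belongs to $A(\Delta)$, the operator $R_\pm$ is a commuting factor of $V$. So $R$ is injective with dense range. By \eqref{sides} and dominated convergence,
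\begin{equation}\label{stable}
(I+iR_+^*)^j\to0\quad\text{and}\quad(I+iR_-^*)^{-j}\to0\quad\text{strongly as }j\to\infty .
\end{equation}

Let $\kappa\in\mathcal K$ be the pair of constant functions $(1,1)/\sqrt2$. With the Riesz functional calculus we define
\[
X:\OO\to\mathcal K,\qquad Xf:=f(R)\kappa .
\]
For each $r>0$ the map $f\mapsto f(R)$ is bounded on $A^2_r$. Every non-zero germ is a power of $z$ times an invertible germ, so $X$ is injective. Finally, for each $L\in\N$,
\begin{equation}\label{small}
(I+\gamma R^L)^{-1}\kappa\to0\qquad(\gamma\to+\infty).
\end{equation}
Indeed, the zeros of $1+\gamma z^L$ are the points $\gamma^{-1/L}\zeta$ with $\zeta^L=-1$. By \eqref{cusp}, $|1+\gamma z^L|$ is bounded below on $K$, uniformly for large $\gamma$. So the operators $(I+\gamma R^L)^{-1}$ are uniformly bounded. On the dense range of $R^L$ they tend to $0$, since $\gamma(I+\gamma R^L)^{-1}R^L=I-(I+\gamma R^L)^{-1}$.
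\end{example}

We now place copies of $R$ inside almost normal matrices. The smallest singular value of a matrix $A$ is denoted by $s_{\min}(A)$.

\begin{thm}\label{blocks}
Let $\eps,\rho>0$ and $d,n\in\N$. Then there are $L\in\N$, an operator $A^0$ on $\C^L$, a unit vector $\xi^0\in\C^L$ and consecutive intervals $I_0,I_1,\dots,I_d$ in $\{0,\dots,L-1\}$, each of length at least $n$ and with $0\in I_0$, such that the following holds.
\begin{itemize}
\item[(a)] $A^0e_j\in\spn\{e_k:k\ge j+n\}$ for all $j$.
\item[(b)] The matrix $A=A^0$ satisfies $\|A\|<\mu$, $\|A^*A-AA^*\|<\eps$ and
\[
\sup_{\lambda\in\C}|s_{\min}(A-\lambda)-\dist(\lambda,E)|<\eps .
\]
\item[(c)] $\|q(A^0)\|\le\max_{E_\rho}|q|$ for all polynomials $q$.
\item[(d)] For $f\in\OO$ the vector $f(A^0)\xi^0$ vanishes on $I_0$, and its restrictions to $I_1,\dots,I_d$ all have the same norm $\chi(f)/\sqrt d$, where
\[
\big|\chi(f)-\|Xf\|\big|\le\eps|f|_\rho .
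\]
\end{itemize}
\end{thm}

\begin{proof}
1. Let $\Omega:=\{z:|z|<\mu,\ \dist(z,E)<\min(\rho,\eps/2)\}$. For $l\in\N$ the function $\omega_l(w):=1/(1+l(1-w))$ maps $\oD$ into $\Delta$. We identify $\C^l$ with the space of functions in $L^2(0,1)$ which are constant on the intervals $(j/l,(j+1)/l)$, and we extend operators on $\C^l$ by zero to $L^2(0,1)$. Then
\[
V_l:=\omega_l(S_l)=\frac1{l+1}\sum_{j\ge0}\Big(\frac l{l+1}\Big)^jS_l^j
\]
is an integral operator whose kernel converges boundedly almost everywhere to that of $V$. So $V_l\to V$ in norm. By von Neumann's inequality $\|\Psi(V_l)\|\le\max_\Delta|\Psi|$ for $\Psi\in A(\Delta)$, and pol\-y\-no\-mi\-al approximation gives $\Psi_\pm(V_l)\to R_\pm$ in norm. Put
\[
\psi_\pm:=\big(1-2|\Psi_\pm(\omega_l(0))|/\mu\big)\big(\Psi_\pm\circ\omega_l-\Psi_\pm(\omega_l(0))\big).
\]
Then $\psi_\pm(0)=0$. Since $0\ne\Psi_\pm(\omega_l(0))\to0$, we have $\psi_\pm(\oD)\subset\Omega$ for large $l$, and the nilpotent operators $R_l:=\psi_+(S_l)\oplus\psi_-(S_l)$ converge to $R$ in norm. By Cauchy's formula on $|z|=\rho/2$ we can fix $l$ so large that, in addition, $\|f(R_l)-f(R)\|\le\eps|f|_\rho$ for all $f\in\OO$. We put $\chi(f):=\|f(R_l)\kappa\|$ and note that $\kappa\in\C^l\oplus\C^l$.

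We also choose a function $\psi_0$, holomorphic near $\oD$, with $\psi_0(0)=0$ and $\psi_0(\oD)\subset\Omega$, and such that each point of $E$ has distance less than $\eps/2$ from $\psi_0(\oD)$. For $\tau<1$ close to $1$ the connected set $\tau E$ lies in $\Omega$. So we may take $\psi_0(w)=\varphi(\tau'w)$, where $\varphi$ is a covering map of $\DD$ onto the component of $0$ in $\Omega$ with $\varphi(0)=0$, and $\tau'<1$ is close to $1$. The set $E':=\psi_+(\oD)\cup\psi_-(\oD)\cup\psi_0(\oD)$ has Hausdorff distance at most $\eps/2$ from $E$.

2. For an integer $h\ge l$ let $Y$ be the weighted shift on $\C^{3h}$ with $Ye_{3h-1}=0$ and
\[
Ye_{j-1}=\alpha_je_j,\qquad\alpha_j:=\big(\min(j,h,3h-j)/h\big)^{1/2}\qquad(1\le j<3h).
\]
It is a contraction with $\|Y^*Y-YY^*\|\le1/h$. Given $w=|w|e^{i\theta}\in\oD$, let $v$ be the sum of the vectors $e^{-ij\theta}e_j$ over $\lfloor\sqrt h\rfloor$ consecutive indices with $\alpha_j^2=|w|^2+O(h^{-1/2})$. Then $\|(Y-w)v\|=O(h^{-1/4})\|v\|$, uniformly in $w$. We put
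\[
A':=\psi_+(Y)\oplus\psi_-(Y)\oplus\psi_0(Y).
\]
By von Neumann's inequality, $A'$ satisfies (c), $\|A'\|<\mu$ and $s_{\min}(A'-\lambda)\ge\dist(\lambda,E')$. Approximating $\psi_\pm$ and $\psi_0$ uniformly by polynomials, we see that, as $h\to\infty$, the self-commutator of $A'$ tends to $0$ and $s_{\min}(A'-\lambda)\le\dist(\lambda,E')+o(1)$ uniformly in $\lambda$. We fix $h$ so large that $A'$ satisfies (b).

3. In each of the first two summands of $A'$ we call $e_h,\dots,e_{h+l-1}$ the window. All summands are strictly lower triangular, and the compression of $A'$ to the two windows is $R_l$. We take the direct sum of $d$ copies of $A'$ and list its basis vectors as follows, keeping the order within each summand. First come all vectors which precede a window. Then come the two windows of the first copy, those of the second copy, and so on. All remaining vectors come last. The resulting matrix is still strictly lower triangular. Let $\xi'$ be the vector which equals $\kappa/\sqrt d$ on each of the $d$ pairs of windows and vanishes elsewhere.

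Let $A^0$ be the tensor product of this matrix with the identity of $\C^n$, where each basis vector is replaced by $n$ consecutive ones, and let $\xi^0:=\xi'\otimes e_0$. Then (a) holds, and (b) and (c) are inherited from $A'$. If $I_0$ corresponds to the vectors preceding the windows and $I_1,\dots,I_d$ to the pairs of windows, then (d) follows from triangularity.
\end{proof}

We turn to the construction of the Hilbert space. Let $0<\eps_0<1/10$ and $r_0:=\min(\eps_0,\mu)$. We start with $W_0:=A^2_{r_0}$ and $\rho_1:=r_0/2$, and we define Hilbert spaces $(W_m,\|\cdot\|_m)$ of germs inductively. Suppose that $W_0,\dots,W_{m-1}$ and $\rho_m$ are given, with
\[
\beta_m:=1+\sum_{j<m}\sup\{|u|_{\rho_m}:\|u\|_j\le1\}<\infty .
\]
We put $\mathcal B_m:=\{F\in\OO:|F|_{\rho_m}\le\beta_m\}$ and choose $\eps_m>0$ with
\begin{equation}\label{eps}
\eps_m\beta_m\le\eps_{m-1}/2,\qquad\eps_m\le c_{m-1}/4,\qquad\eps_m\|G_{m-1}\|\le\eps_{m-1}/2 .
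\end{equation}
Here $c_{m-1}$ and $G_{m-1}$ come from step (D) below, and the last two conditions are omitted for $m=1$. In particular, $\eps_m\beta_m\le2^{-m}\eps_0$. In the following four steps we mostly drop the index $m$.

\smallskip
(A) \emph{The matrix.} By Montel's theorem, the set $\mathcal F:=\{F\in\mathcal B:\|XF\|\ge1/m\}$ is compact for locally uniform convergence in $\DD_\rho$. As it does not contain $0$, there is $n\ge2$ with $\ord F<n$ for all $F\in\mathcal F$. We choose $d\ge2/\eps^2$ and apply Theorem \ref{blocks}. Since $A^0$ is nilpotent, there is $\Gamma\ge1$ with $\|q(A^0)\|\le\Gamma|q|_\rho$ for all $q\in\OO$. We put $\eta:=\eps/(\Gamma\beta)$ and
\[
A:=A^0+\delta S_L,\qquad\xi:=\xi^0+\delta e_0 .
\]
Here $\delta>0$ is so small that the nilpotent matrix $A$ still satisfies (b) and that
\begin{equation}\label{pert}
\|q(A)-q(A^0)\|\le\eta|q|_\rho,\qquad\|q(A)\xi-q(A^0)\xi^0\|\le\eta|q|_\rho\qquad(q\in\OO).
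\end{equation}
For $j<L$, the first non-zero coordinate of $A^j\xi$ has index $j$. Hence there is $\Lambda\ge1$ such that, for all $f\in\OO$, $v\in\C^L$ and $\nu\ge0$,
\begin{equation}\label{Lambda}
\begin{gathered}
\|P_\nu f(A)\xi\|\le\Lambda\max_{j<\nu}|\hat f(j)|,\qquad
\|v-P_\nu v\|\le\Lambda\max_{\nu\le j<L}|\langle A^j\xi,v\rangle|,\\
\sum_{j<L}|\hat f(j)|\le\Lambda\|f(A)\xi\|,
\end{gathered}
\end{equation}
where empty maxima are $0$. We put $r=r_m:=\min(\eps\rho,\eta/(4\Lambda))$.

\smallskip
(B) \emph{The space.} For a number $\gamma\ge2$ we put $\phi(z):=1+\gamma z^L$ and
\[
W_m:=\{f\in\OO:\phi f\in A^2_r\},\qquad\|f\|_m^2:=\|f(A)\xi\|^2+\|\phi f\|_{A^2_r}^2 .
\]
Since $\phi(A)=I$, there is $C_0\ge1$, independent of $\gamma$, with
\[
\|p\|_{A^2_r}\le\|p/\phi\|_m\le C_0\|p\|_{A^2_r}\qquad(p\in A^2_r).
\]
So $W_m$ is a Hilbert space. Locally uniform convergence in $\DD_\rho$ implies convergence in $W_m$, and $\mathcal B$ is a compact subset of $W_m$. For $f\in\OO$ let $f^\flat:=\sum_{j\ge0}\hat f(L+j)z^j$ be the $L$-th Taylor shift of $f$. We fix $\gamma$ so large that Theorem \ref{key} applies to $\mathcal F$, with $C:=C_0+\beta+1$ and with $\eta/(2\Lambda)$ in place of $\eta$, and that
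\begin{align}
\|X(qu)\|&\le\eps|q|_\rho\|u\|_m&&(u\in W_m,\ |q|_\rho<\infty),\label{X}\\
\gamma^{-1}\|a^\flat(A)\xi\|&\le\eps&&(\|a\|_{A^2_r}\le C).\label{flat}
\end{align}
Condition \eqref{X} can be met by \eqref{small}, because $X(qu)=q(R)(\phi u)(R)\phi(R)^{-1}\kappa$.

\smallskip
(C) \emph{The next radius.} The set
\[
\mathcal G_m:=\{\phi\cdot(F+u):\ F\in\mathcal B,\ \|u\|_m\le1,\ \|(F+u)(A)\xi\|\ge1/m\}
\]
is weakly compact in $A^2_r$, and its elements have order less than $L$. We choose $0<\rho_{m+1}<\min(r,\gamma^{-2})$ so small that Remark \ref{division} applies to $\mathcal G_m$ with $1/(\gamma C_0)$ in place of $\eta$. As $|\phi|\ge1/2$ on $\DD_{\rho_{m+1}}$, we have $\beta_{m+1}<\infty$.

\smallskip
(D) \emph{Two consequences of the injectivity of $X$.} The set
\[
\mathcal C_m:=\{F+u:\ F\in\mathcal B,\ \|F\|_m\ge1/m,\ \|u\|_m\le\|F\|_m/2\}
\]
is weakly compact in $W_m$ and does not contain $0$. So there is $c_m>0$ with $\|Xf\|\ge c_m$ for all $f\in\mathcal C_m$.

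Next, let $u_j\in W_j$ satisfy $\sum_{j\le m}\|u_j\|_j^2\le1$, and put $F:=\sum_{j<m}u_j\in\mathcal B$. Since $(\phi u_m)^\flat=u_m^\flat+\gamma u_m$, condition \eqref{flat} with $a=F+\phi u_m$ gives
\[
\big\|-\gamma^{-1}(F+u_m)^\flat(A)\xi-u_m(A)\xi\big\|\le\eps .
\]
Thus the $L$ coordinates of $-\gamma^{-1}(F+u_m)^\flat(A)\xi$ are bounded linear functionals on $W_0\oplus\dots\oplus W_m$. They vanish on the kernel of the operator $(u_j)\mapsto X(u_0+\dots+u_m)$, and hence they lie in the closure of the range of its adjoint. So there is a bounded operator $G_m:\mathcal K\to\C^L$ with
\begin{equation}\label{G}
\|G_mX(u_0+\dots+u_m)-u_m(A)\xi\|\le2\eps_m\quad\text{whenever}\quad\sum_{j\le m}\|u_j\|_j^2\le1 .
\end{equation}
This completes the induction.

\smallskip
Let $\mathcal W$ be the Hilbert direct sum of the spaces $W_m$, $m\ge0$. Let $\mathcal N\subset\mathcal W$ be the closure of the set of finitely supported sequences $(u_m)$ with $\sum u_m=0$ in $\OO$, and put
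\[
H:=\mathcal W/\mathcal N .
\]
Since $\rho_m\to0$, each germ belongs to some $W_m$ and defines an element of $H$ which does not depend on $m$. If $|f|_{\rho_m}<\infty$, the Taylor series of $f$ converges in $W_m$. Hence the polynomials are dense in $H$.

Multiplication by a polynomial $q$ has norm at most $\max(\|q(A_m)\|,|q|_{r_m})$ on $W_m$, $m\ge1$. Thus multiplication by $z$ induces an operator $M$ on $H$ with $\|M\|\le\mu$. From (c) and \eqref{pert} we also get
\begin{equation}\label{mult}
\|qu\|_m\le2\max_{E_{\rho_m}}|q|\;\|u\|_m\qquad(u\in W_m,\ m\ge1).
\end{equation}
By \eqref{X}, the map $(u_m)\mapsto\sum Xu_m$ induces a bounded operator $X:H\to\mathcal K$, and $XM=RX$. Since $X$ is injective on $\OO$, the space $H$ contains $\OO$ and is infinite-dimensional.

\begin{thm}\label{cyclic}
The operator $M$ has no non-trivial closed invariant subspace.
\end{thm}

\begin{proof}
Let $x\in H$ with $0<\|x\|\le1$, and let $y$ be a linear functional on $H$ with $\|y\|\le1$ and $y(M^jx)=0$ for all $j\ge0$. We show that $y(1)=0$. By the Hahn--Banach theorem, the invariant subspace generated by $x$ then contains the cyclic vector $1$, and so it equals $H$.

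We represent $x$ by a sequence $(u_m)$ with $\sum\|u_m\|_m^2\le1$, and we put $F_m:=\sum_{j<m}u_j$. Then $F_m\in\mathcal B_m$, $F_m\to x$ in $H$, and for all polynomials $q$
\begin{equation}\label{ann}
y(qF_m)=-\sum_{j\ge m}y(qu_j).
\end{equation}
If $y_m$ denotes the norm of $y$ on $W_m$, then $\sum y_m^2\le1$.

1. We first show that $Xx\ne0$. For large $m$ we have
\[
\|F_m\|_m\ge\|F_m\|_H\ge\max(1/m,\,2\|u_m\|_m),
\]
and thus $F_{m+1}\in\mathcal C_m$. By \eqref{X} and \eqref{eps}, $\|Xx\|\ge c_m-\sum_{j>m}\eps_j\ge c_m/2$.

We put $c:=\|Xx\|/2$ and write $\chi_m$ for the function $\chi$ from step $m$. Since $XF_m\to Xx$ and $\eps_m\beta_m\to0$, we have $F_m\in\mathcal F_m$ and $\chi_m(F_m)\ge c$ for all large $m$.

2. We claim that there are numbers $\theta_m\ge0$ with $\sum\theta_m<\infty$ such that, for all large $m$ and all polynomials $q$ with $q(0)=0$,
\begin{equation}\label{level}
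|y(qu_m)|\le\theta_m\|X(qF_m)\|+6\cdot2^{-m}|q|_{\rho_m}.
\end{equation}
We fix a large $m$, write $F=F_m$ and $u=u_m$, and use the notation of steps (A) and (B). Put $a:=F+\phi u$ and $\ell(f):=y(f/\phi)$ for $f\in\OO$. Then $\|a\|_{A^2_r}\le\beta+1$ and $a+\gamma z^LF=\phi F_{m+1}$.

We check the assumptions of Theorem \ref{key}. Condition (i) holds with the constant $C_0$. Condition (ii) follows from $\gamma\ell(z^{L+j})=y(z^j)-\ell(z^j)$ and $\|z^j\|_0\le1$. For polynomials $q$, condition (iii) holds with the constant $2$ by \eqref{ann} and \eqref{mult}, since $\rho_j<\gamma^{-2}$ for $j>m$. It extends to rational $q$ by Runge's theorem, because uniform convergence $q_k\to q$ on $E_{1/\gamma^2}$ implies $q_kF_{m+1}\to qF_{m+1}$ in $W_{m+1}$. Let $\nu$ be the index given by Theorem \ref{key}.

By the definition of $\|\cdot\|_m$ there are $v\in\C^L$ and $w\in A^2_r$, both of norm at most $y_m$, with
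\[
y(f)=\langle f(A)\xi,v\rangle+\langle\phi f,w\rangle_{A^2_r}\qquad(f\in W_m).
\]
For $\nu+n\le j<L$ we get $|\langle A^j\xi,v\rangle|\le|\ell(z^j)|+2r\le\eta/\Lambda$. With $b:=u(A)\xi$ we have $a(A)\xi=b+F(A)\xi$ and $\|b\|\le\|u\|_m\le1$. Thus \eqref{Lambda} and \eqref{pert} give
\begin{equation}\label{cut}
\|v-P_{\nu+n}v\|\le\eps/\Gamma,\qquad\|P_\nu(b+F(A^0)\xi^0)\|\le2\eps/\Gamma .
\end{equation}

Now let $q(0)=0$ and $|q|_\rho\le1$. By the Schwarz lemma, $|\langle q\phi u,w\rangle|\le|q|_r\le\eps$. Together with \eqref{pert} and the first inequality in \eqref{cut}, this yields
\[
|y(qu)-\langle P_{\nu+n}q(A^0)b,v\rangle|\le3\eps .
\]
From (a) and $q(0)=0$ it follows that $P_{\nu+n}q(A^0)=P_{\nu+n}q(A^0)P_\nu$. So the second inequality in \eqref{cut} allows us to replace $b$ by $-F(A^0)\xi^0$, and we obtain
\begin{equation}\label{replace}
|y(qu)|\le y_m\|P_{\nu+n}(qF)(A^0)\xi^0\|+5\eps .
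\end{equation}

Let $J$ be the number of intervals among $I_1,\dots,I_d$ which are contained in $[0,\nu)$. By (d) and \eqref{cut},
\[
c\sqrt{J/d}\le\|P_\nu F(A^0)\xi^0\|\le\|u_m\|_m+2\eps_m .
\]
The right-hand side tends to $0$, so $J\le d-2$ if $m$ is large. Then all indices less than $\nu+n$ lie in $I_0\cup\dots\cup I_{J+2}$, and (d) gives
\[
\|P_{\nu+n}(qF)(A^0)\xi^0\|\le\sqrt{(J+2)/d}\,\|X(qF)\|+\eps\beta .
\]
Since $\sqrt{2/d}\le\eps\le\eps\beta\le2^{-m}$, we obtain \eqref{level} from \eqref{replace}, with
\[
\theta_m:=y_m\big((\|u_m\|_m+2\eps_m)/c+\eps_m\big).
\]
These numbers are summable by the Cauchy--Schwarz inequality.

3. By \eqref{X} we have $\|X(qF_m)\|\le\|X(qF_k)\|+|q|_{\rho_k}$ for $m\ge k\ge1$. Hence \eqref{ann} and \eqref{level} show that, for large $k$,
\begin{equation}\label{sum}
|y(qF_k)|\le\Theta_k\big(\|X(qF_k)\|+|q|_{\rho_k}\big),\qquad\Theta_k:=\sum_{m\ge k}(\theta_m+6\cdot2^{-m}),
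\end{equation}
for all polynomials $q$ with $q(0)=0$. This remains true for all $q\in\OO$ with $q(0)=0$ and $|q|_{\rho_k}<\infty$. Indeed, the Fej\'er means $q_j$ of the Taylor series of $q$ satisfy $q_j(0)=0$, $|q_j|_{\rho_k}\le|q|_{\rho_k}$ and $q_jF_k\to qF_k$ in $W_k$.

4. For large $m$, again in the notation of step $m$, we have
\[
\|F_{m+1}(A)\xi\|\ge\chi_m(F_m)-\eps_m-\|u_m\|_m\ge1/m ,
\]
so that $\phi F_{m+1}\in\mathcal G_m$. Multiplying the germ provided by step (C) by $\gamma$, we obtain $q\in\OO$ with $q(0)=0$, $|q|_{\rho_{m+1}}\le1$ and $\|q\phi F_{m+1}-\gamma z^L\|_{A^2_r}\le1/C_0$. The germ
\[
f:=1-qF_{m+1}=\frac1\phi+\frac{\gamma z^L-q\phi F_{m+1}}{\phi}
\]
belongs to $W_m$, and $\|f\|_m\le\|\xi\|+2r+1\le4$. By \eqref{X}, $\|X(qF_{m+1})\|=\|\kappa-Xf\|\le2$. Now \eqref{sum} with $k=m+1$ gives
\[
|y(1)|\le|y(f)|+|y(qF_{m+1})|\le4y_m+3\Theta_{m+1}.
\]
Letting $m\to\infty$, we conclude that $y(1)=0$.
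\end{proof}

\begin{thm}\label{normal}
There is a normal operator $N'$ on $H$ with spectrum $E$ such that $M-N'$ is compact. The norm of $M-N'$ is as small as we please if $\eps_0$ is chosen small enough.
\end{thm}

\begin{proof}
1. For $m\ge1$ define the contraction $\pi_m:W_m\to\C^{L_m}$ by $\pi_mf:=f(A_m)\xi_m$. By the third inequality in \eqref{Lambda}, each $b\in\C^{L_m}$ equals $\pi_m(p/\phi_m)$ for a polynomial $p$ of degree less than $L_m$ with $\|p\|_{A^2_{r_m}}\le2r_m\Lambda_m\|b\|\le\eps_m\|b\|$. So
\[
\|b\|^2=\langle p/\phi_m,\pi_m^*b\rangle\le(1+\eps_m^2)^{1/2}\|b\|\,\|\pi_m^*b\|,
\]
and therefore $\|I-\pi_m\pi_m^*\|\le\eps_m^2$. By the definition of the inner product, multiplication by $z$ on $W_m$ equals $\pi_m^*A_m\pi_m+D_m$ with $\|D_m\|\le r_m$. Let $D_0$ be multiplication by $z$ on $W_0$. We put
\[
\mathbf A:=\bigoplus_{m\ge1}A_m,\qquad\mathbf D:=\bigoplus_{m\ge0}D_m,\qquad\Pi(u_m)_{m\ge0}:=(\pi_mu_m)_{m\ge1}.
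\]
We identify $H$ with $\mathcal N^\perp\subset\mathcal W$ and write $Q$ for the orthogonal projection onto $H$. With $U:=\Pi|_H$ we have
\[
M=U^*\mathbf AU+Q\mathbf D|_H .
\]

2. The unit ball of $W_m$ lies in $\mathcal B_{m+1}$, which is compact in $W_{m+1}$. So $Q|_{W_m}$ is compact for each $m$. As $r_m\to0$, the operator $Q\mathbf D$ is compact, and its norm is at most $\eps_0$.

Let $(u_j)\in\mathcal N$ have norm at most $1$. Then $\sum Xu_j=0$, and so $\|X(u_0+\dots+u_m)\|\le2\eps_{m+1}$ by \eqref{X}. From \eqref{G} and \eqref{eps} we get $\|\pi_mu_m\|\le3\eps_m$. Since each $\pi_m$ has finite rank, $\Pi(I-Q)$ is compact, and its norm is at most $3\eps_0$. Hence
\[
I-UU^*=(I-\Pi\Pi^*)+\Pi(I-Q)\Pi^*
\]
is compact and of norm at most $10\eps_0^2$. Thus $U_0:=(UU^*)^{-1/2}U$ is a coisometry, and both $U-U_0$ and $M-U_0^*\mathbf AU_0$ are compact and of norm $O(\eps_0)$.

3. By (b) and Lin's theorem there are normal matrices $N_m$ such that the distances $\|A_m-N_m\|$ tend to $0$ as $m\to\infty$ and are uniformly small if $\eps_0$ is small. Again by (b), the Hausdorff distance between $\sigma(N_m)$ and $E$ is at most $\eps_m+\|A_m-N_m\|$. Moving each eigenvalue to a nearest point of $E$, we may assume in addition that $\sigma(N_m)\subset E$. Then $\bigoplus N_m$ has spectrum $E$. The operator $N':=U_0^*(\bigoplus N_m)U_0$ is unitarily equivalent to the direct sum of $\bigoplus N_m$ and a zero operator. Since $0\in E$, it has the required properties.
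\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The complex conjugate of $E$ is admissible as well, and we carry out the construction for this set. By Theorem \ref{normal}, $M^*$ is a small compact perturbation of a normal operator with spectrum $E$. By the Weyl--von Neumann--Berg theorem, if $\eps_0$ is small enough, $M^*$ is unitarily equivalent to an operator $B=N+C$ with $C$ compact and $\|C\|<\eps$.

By Theorem \ref{cyclic}, neither $B$ nor $B^*$ has invariant subspaces. So $B-\lambda$ is always injective with dense range, and it is invertible whenever it is Fredholm. Thus $\sigma(B)$ equals the essential spectrum of $N$, which is $E$. Together with $\|M\|\le\mu$ this gives $\|B\|=\mu=\|N\|$.

It remains to show that $T=I+iM^*$ is topologically mixing. Let $H_+$ be the set of all $x\in H$ with $T^jx\to0$. Let $H_-$ be the set of all $x\in H$ for which there is a sequence $x_j\to0$ with $T^jx_j=x$ for all $j$. Both sets are $T$-invariant linear subspaces. From $TX^*=X^*(I+iR^*)$ and \eqref{stable} we see that $X^*(1,0)\in H_+$ and $X^*(0,1)\in H_-$. These two vectors are non-zero, because their inner products with the germ $1$ equal $1/\sqrt2$. As $T$ has no invariant subspaces, $H_+$ and $H_-$ are dense. We conclude as in Kitai's criterion (see \cite[Chapter 3]{GEP}): if $x'\in H_+$ and $x\in H_-$, with $x_j$ as above, then $x'+x_j\to x'$ and $T^j(x'+x_j)\to x$. Hence $T$ is topologically mixing.
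\end{proof}

\begin{remark}
1. Every non-zero vector is cyclic for $T$, and for essentially normal operators ``cyclic'' cannot be improved to ``hypercyclic''. If the spectral radius of such an operator $T$ exceeds $1$, then some orbit tends to infinity (\cite{MV}). Otherwise all powers of $T$ have essential norm at most $1$, and Lomonosov's inequality (\cite{Lo}) yields non-zero vectors $x,y$ for which $\langle T^jx,y\rangle$ is bounded.

2. The spectra in Theorem \ref{main} have interior points, which are swept out by the varying weights in the proof of Theorem \ref{blocks}. The construction says nothing about compact perturbations of self-adjoint or unitary operators, or about perturbations of finite rank.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACM} S. Axler, J. B. Conway, G. McDonald, Toeplitz operators on Bergman spaces, Canad. J. Math. 34 (1982), 466--483.

\bibitem{BayMath} F. Bayart, \'E. Matheron, Dynamics of linear operators, Cambridge University Press, 2009.

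\bibitem{BFM} H.-P. Beise, L. Frerick, J. M\"uller, Mixing operators with prescribed unimodular eigenvalues, arXiv:2001.07389.

\bibitem{Berg1} I. D. Berg, An extension of the Weyl--von Neumann theorem to normal operators, Trans. Amer. Math. Soc. 160 (1971), 365--371.

\bibitem{Berg2} I. D. Berg, On approximation of normal operators by weighted shifts, Michigan Math. J. 21 (1974), 377--383.

\bibitem{BDF} L. G. Brown, R. G. Douglas, P. A. Fillmore, Unitary equivalence modulo the compact operators and extensions of $C^*$-algebras, Lecture Notes in Math. 345, Springer, 1973, 58--128.

\bibitem{Br1} S. W. Brown, Some invariant subspaces for subnormal operators, Integral Equations Operator Theory 1 (1978), 310--333.

\bibitem{Br2} S. W. Brown, Hyponormal operators with thick spectra have invariant subspaces, Ann. of Math. 125 (1987), 93--103.

\bibitem{Br3} S. W. Brown, Lomonosov's theorem and essentially normal operators, New Zealand J. Math. 23 (1994), 11--18.

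\bibitem{BCP} S. W. Brown, B. Chevreau, C. Pearcy, On the structure of contraction operators. II, J. Funct. Anal. 76 (1988), 30--55.

\bibitem{Cl} Claude (Anthropic), preprint on the negative solution of the invariant subspace problem for Hilbert space, December 2026; quoted from \cite{QQ}, \cite{Lp} and \cite{Conv}.

\bibitem{Dav} K. R. Davidson, $C^*$-algebras by example, American Mathematical Society, 1996.

\bibitem{Enflo} P. Enflo, On the invariant subspace problem for Banach spaces, Acta Math. 158 (1987), 213--313.

\bibitem{GMM} S. Grivaux, \'E. Matheron, Q. Menet, Linear dynamical systems on Hilbert spaces: typical properties and explicit examples, Mem. Amer. Math. Soc. 269 (2021), no. 1315.

\bibitem{GR} S. Grivaux, M. Roginskaya, On Read's type operators on Hilbert spaces, Int. Math. Res. Not. (2008), Art. ID rnn083.

\bibitem{GEP} K.-G. Grosse-Erdmann, A. Peris Manguillot, Linear chaos, Springer, 2011.

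\bibitem{Lin} H. Lin, Almost commuting selfadjoint matrices and applications, Fields Inst. Commun. 13 (1997), 193--233.

\bibitem{Lo} V. Lomonosov, An extension of Burnside's theorem to infinite-dimensional spaces, Israel J. Math. 75 (1991), 329--339.

\bibitem{MV} V. M\"uller, J. Vr\v sovsk\'y, Orbits of linear operators tending to infinity, Rocky Mountain J. Math. 39 (2009), 219--230.

\bibitem{Read} C. J. Read, A solution to the invariant subspace problem, Bull. London Math. Soc. 16 (1984), 337--401.

\bibitem{Si} A. Simoni\v c, An extension of Lomonosov's techniques to non-compact operators, Trans. Amer. Math. Soc. 348 (1996), 975--995.

\bibitem{QQ} Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces, arXiv:2612.11974.

\bibitem{Lp} Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces, arXiv:2612.12033.

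\bibitem{Conv} Invariant convex sets for operators without non-trivial invariant subspaces, arXiv:2612.15738.

\end{thebibliography}

\end{document}
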